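\documentclass{article}
\usepackage{amsmath,amssymb}
\def\Q{\mathbb{Q}}
\def\Z{\mathbb{Z}}
\def\C{\mathbb{C}}
\def\bQ{\bar{\Q}}
\def\bK{\bar{K}}
\def\bX{\bar{X}}
\def\G{\Gamma}
\def\hG{\hat{\Gamma}}
\def\g{\mathfrak{g}}
\def\fu{\mathfrak{u}}
\def\cS{\mathcal{S}}
\def\cX{\mathcal{X}}
\def\cO{\mathcal{O}}
\def\cF{\mathcal{F}}
\def\D{\mathbf{D}}
\def\bL{\mathbb{L}}
\def\End{\mathrm{End}}
\def\Aut{\mathrm{Aut}}
\def\gr{\mathrm{gr}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{claim}[thm]{Claim}

\title{Rigid local systems and the theorem of Siegel\\ in arbitrary dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

One expects a sufficiently non-abelian fundamental group to account, by itself, for the scarcity of integral points on a variety. Kim realized this expectation for the thrice-punctured line \cite{Kim1} and for punctured elliptic curves with complex multiplication \cite{Kim2}, by finding quotients of the fundamental group along which local Galois cohomology outgrows global Galois cohomology. Coates and Kim \cite{CK} carried the argument to curves with CM Jacobians, and Zehavi \cite{Ze} has recently removed the hypothesis of complex multiplication. The finiteness obtained in this way is that of Siegel and Faltings. We will give a criterion, valid in every dimension, whose hypothesis involves nothing but the topological fundamental group and its loops at infinity.

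Let $K\subset\C$ be a number field and let $\bX/K$ be smooth, projective and geometrically connected. Let $X$ be the complement of a strict normal crossings divisor with geometrically irreducible components $D_1,\dots,D_s$. Write $\G=\pi_1(X(\C))$, and let $\gamma_i\in\G$ be a loop around $D_i$. A complex local system $V$ of rank $n\geq2$ is \emph{strongly irreducible} if it is irreducible on every subgroup of finite index. It is \emph{cohomologically rigid} if
$$H^1(\G,\End^0V)\longrightarrow\prod_iH^1(\langle\gamma_i\rangle,\End^0V)$$
is injective, where $\End^0$ denotes endomorphisms of trace zero. Let
$$m(V)\in\{1,2,\dots,\infty\}$$
be the order of the subgroup of $\C^*$ generated by the eigenvalues of $\gamma_1,\dots,\gamma_s$ on $\End\,V$.

\begin{thm}\label{A}
Suppose that $X$ carries a strongly irreducible, cohomologically rigid local system $V$ with $m(V)=\infty$. Then the $S$-integral points of $X$ are not Zariski dense, for any model of $X$ over the $S$-integers of any finite extension of $K$.
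\end{thm}

For $\mathbb{P}^1\setminus\{0,1,\infty\}$ the hypothesis is Riemann's rigidity of the hypergeometric equation, and the conclusion is Siegel's theorem.

There is a more precise statement, in which the points may meet the boundary. Let $S$ be a finite set of places outside of which $\bX$ and its divisor have a good model. For $e=(e_1,\dots,e_s)$ with $1\leq e_i\leq\infty$, let $X(e,S)$ be the set of $x\in X(K)$ whose intersection number with $D_i$, at each prime outside $S$, is divisible by $e_i$. When $e_i=\infty$ this means that the number is zero. We say that $V$ is \emph{of geometric origin} if, on a dense open subset of $X_{\bK}$, it is a summand of the cohomology of a smooth projective family.

\begin{thm}\label{B}
There is a constant $N$, depending only on $K$, $X\subset\bX$ and $n$, with the following property. Let $V$ be strongly irreducible of rank $n$, and either cohomologically rigid or of geometric origin. Let $e_i$ be the order of $\gamma_i$ in $\mathrm{PGL}(V)$. If
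$$N<m(V)<\infty,$$
then $X(e,S)$ is not Zariski dense for any $S$.
\end{thm}

\begin{cor}\label{C}
If $X$ has a Zariski dense set of $S$-integral points, then in each rank it carries only finitely many strongly irreducible, cohomologically rigid local systems, up to twists of rank one.
\end{cor}

The general results on non-density in higher dimension start from algebro-geometric data. Those of Faltings and Vojta \cite{Vo} require a map to a semi-abelian variety. Those of Lawrence--Venkatesh \cite{LV}, Lawrence--Sawin \cite{LS} and Kr\"amer--Maculan \cite{KM} require a family of varieties over $X$ with big monodromy, whose Hodge numbers satisfy certain inequalities. In Theorem \ref{A} no family is given, and $V$ cannot come from one, since it is not quasi-unipotent at infinity. The local systems into which we deform it are of geometric origin only according to a conjecture of Simpson, which we do not assume. Theorem \ref{B} imposes no condition on the type of the monodromy group or on Hodge numbers.

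The quotients of the fundamental group used here are semi-simple, and the role of the global Selmer variety is played by the set of Galois representations with a given semi-simplification. This framework is due to Lawrence and Venkatesh. So are the ideas of using long Frobenius orbits to make a centralizer small, and of using purity to control subrepresentations. Semi-simplification inside a reductive group is taken from \cite{LS}. What has to be supplied is a reason for a local system about which nothing explicit is known to have many non-trivial $p$-adic Hodge filtrations. We find it in Breuillard's height gap theorem \cite{Br}, so that the argument runs
\begin{quote}
Rigidity $\Rightarrow$ many non-unitary conjugates $\Rightarrow$ a local period domain much larger than the global locus $\Rightarrow$ non-density of global points.
\end{quote}
No $L$-function intervenes. We should also say what is not obtained: the proof does not determine the integral points, and it says nothing about varieties whose local systems are all quasi-unipotent at infinity with small $m(V)$.

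\medskip
Regarding notation, $\hG=\pi_1(X_{\bK})$ is the profinite completion of $\G$, and $\chi$ is the cyclotomic character with values in $\hat\Z^*$. We will often use the fact that conjugation by $g\in\pi_1(X)$ sends $\gamma_i$ to a $\hG$-conjugate of $\gamma_i^{\chi(g)}$. A $\bQ_p$-local system is always defined over a finite extension of $\Q_p$.

\section{A semi-simple quotient of the fundamental group}

The identity component of $\mathrm{Hom}(\G,\C^*)$ is divisible. So after a twist, which changes neither the rigidity nor $m(V)$ nor $e$, we may assume that $\det V$ has finite order. For $V$ of geometric origin this is automatic.

We first reduce to finite $m(V)$. The argument is a variant of one of Esnault and Kerz \cite{EK}.

\begin{lem}\label{spec}
Let $V$ be as in Theorem \ref{A}. For every $N$ there is a strongly irreducible, cohomologically rigid $V'$ of the same rank with $N<m(V')<\infty$.
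\end{lem}

\emph{Proof.} Suppose $(\det V)^a=1$. Let $Y$ be the set of strongly irreducible, cohomologically rigid representations $\G\to\mathrm{GL}_n(\C)$ with $\det^a=1$. By the theorems of Clifford and Jordan, strong irreducibility can be tested on the subgroups of index at most a constant depending on $n$. Hence $Y$ is constructible. So is the set $B\subset(\C^*)^{ns}$ of tuples of eigenvalues of $\gamma_1,\dots,\gamma_s$ on members of $Y$. Let $t\in B$ be a tuple for $V$.

Since $\G$ is finitely generated, we can choose a prime $\ell$ and an isomorphism $\C\simeq\bQ_\ell$ for which $V$ extends to a continuous representation of $\hG$. The conditions defining $Y$ can be read from that representation, because continuous $H^1$ of $\hG$ agrees with $H^1$ of $\G$. They are therefore preserved under conjugation by $\pi_1(X)$, and $t^{\chi(g)}\in B$ for all $g$. The image of $\chi$ is open. It follows that $t^u\in B$ for all positive integers $u\equiv1$ modulo a suitable $M$.

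Let $T$ be the Zariski closure of the group generated by $t^M$. The points $t^u$ are dense in $tT$, so $B$ contains a dense open subset of $tT$. Torsion points are dense in $tT$, as $t^M\in T$. By hypothesis, some ratio of two eigenvalues of one $\gamma_i$ has infinite order at $t$. This ratio is non-constant on every component of $tT$. Thus $B$ contains a torsion point at which its order exceeds $N$. \hfill$\Box$

\medskip
From now on $V$ is as in Theorem \ref{B}, with $m(V)$ finite. Choose $M$ such that $(\det V)^M=1$ and all the $\gamma_i^M$ are unipotent on $V$. In the geometric case, take the union of the conjugates of the given family, over a smaller open set, so that the family is defined over $K$.

For an embedding $\tau:\bK\to\C$, let $X^\tau$ be the resulting complex variety and $\G^\tau$ its fundamental group. Let $\cS^\tau$ be the set of isomorphism classes of strongly irreducible local systems of rank $n$ on $X^\tau$ such that
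\begin{itemize}
\item $\det^M=1$, each $\gamma_i^M$ is unipotent, and $\gamma_i^{e_i}$ is a scalar whenever $e_i<\infty$;
\item the local system is cohomologically rigid, or, in the geometric case, is generically a summand of the cohomology of our family.
\end{itemize}
This set is finite. In the rigid case, the reason is that only finitely many determinants and local conjugacy classes are allowed, and each member is isolated once they are fixed. The set is stable under $\Aut(\C)$ acting on coefficients. Its members are defined over rings of algebraic integers, and they underlie polarized complex variations of Hodge structure. In the rigid case these last two facts are theorems of Esnault--Groechenig \cite{EG} and of Simpson and Mochizuki \cite{Si2,Mo}.

Fix, for each prime $p$, an isomorphism $\iota:\C\simeq\bQ_p$. By integrality, $\iota$ identifies $\cS^\tau$ with the set $\cS_p$ of continuous $\bQ_p$-representations of $\hG$ satisfying the same conditions. The latter set does not depend on $\tau$, and it is permuted by $\pi_1(X)$.

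The Zariski closure of $\G^\tau$ in $\prod_{W\in\cS^\tau}\mathrm{GL}(W)$ has a semi-simple Lie algebra, which we decompose into simple factors
$$\bigoplus_{j\in J^\tau}\g_j .$$
In the same way $\cS_p$ gives a set $J_p$ of simple factors, identified with $J^\tau$ by $\iota$. Each $\g_j$ is a factor of the monodromy Lie algebra of some $W$, so the sum of the factors in its $\G^\tau$-orbit has dimension less than $n^2$. Let $\Lambda(j)$ be the set of eigenvalues of $\gamma_1,\dots,\gamma_s$ on that sum, and let $m(j)$ be the order of the group generated by $\Lambda(j)$. Then
\begin{equation}\label{eig}
|\Lambda(j)|\leq sn^2 .
\end{equation}
The function $m$ on $J_p$ does not depend on $\tau$ and is invariant under $\pi_1(X)$.

By Schur's lemma, the projective monodromy group of $V$ acts faithfully on its Lie algebra, which has at most $n$ simple factors. So we can fix a value $m$ of the function $m(j)$ with
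\begin{equation}\label{mlarge}
m\geq m(V)^{1/n}.
\end{equation}
Let $I^\tau\subset J^\tau$ and $I\subset J_p$ be the sets on which this value is taken.

There is a bound, depending only on $n$, for the number of outer automorphisms of a semi-simple Lie algebra of dimension less than $n^2$. Let $\G'\subset\G^\tau$ be the intersection of all subgroups of index at most this bound. It does not depend on $V$. It acts on the $\g_j$ by inner automorphisms, with Zariski dense image in the product of the adjoint groups $G_j$. In particular the $\g_j$ are pairwise non-isomorphic irreducible representations of $\G'$. Call $j$ \emph{unitary} if the image of $\G'$ in $G_j(\C)$ is relatively compact.

\begin{prop}\label{gap}
There is an $\epsilon>0$, depending only on $K$, $X$ and $n$, such that for every $\tau$ at least $\epsilon|I|$ elements of $I^\tau$ are not unitary.
\end{prop}

\emph{Proof.} The variety $X^\tau$ depends only on $\tau|K$, so we may fix $\tau$. Fix also a finite symmetric generating set $A$ of $\G'$.

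For a finite set $F$ of matrices over a number field $E$ and a place $v$ of $E$, let $R_v(F)=\lim_k\|F^k\|_v^{1/k}$ be the joint spectral radius. Breuillard's theorem \cite{Br} gives a constant $\epsilon_0>0$, depending only on the size of the matrices, such that
\begin{equation}\label{height}
\frac1{[E:\Q]}\sum_v[E_v:\Q_v]\log^+R_v(F)\ \geq\ \epsilon_0
\end{equation}
whenever $F$ generates a group that is not virtually solvable. We take one $\epsilon_0$ for all sizes up to $n^2$.

Each $\g_j$ is an irreducible summand of a polarized complex variation of Hodge structure on the cover defined by $\G'$, and so is such a variation itself. By Deligne \cite[\S1]{De1}, the trace of any fixed element of $\G'$ is bounded on all such variations of rank at most $n^2$. They therefore lie in a compact subset of the character variety. By the theorem of Kempf and Ness they can be conjugated into a compact set of representations. Hence there is a $C>1$, independent of $V$ and $j$, that bounds the complex joint spectral radius of $A$ on $\g_j$.

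Now $\Aut(\C)$ permutes $I^\tau$. Let $j\in I^\tau$, realize the representation $\g_j$ over a number field $E$, and let $F$ be the image of $A$. The embeddings $E\to\C$ give the members of the orbit of $j$, each equally often. In (\ref{height}) the finite places contribute zero, by integrality. The embeddings that give unitary factors also contribute zero, and each of the others contributes at most $(\log C)/[E:\Q]$. So the proportion of non-unitary factors in each orbit is at least $\epsilon_0/\log C$. \hfill$\Box$

\section{The period map}

Put
$$\g=\bigoplus_{j\in I}\g_j,\qquad G=\prod_{j\in I}G_j=\Aut(\g)^\circ,$$
with coefficients in $\bQ_p$. Since $\pi_1(X)$ permutes $\cS_p$, its action on $\hG$ induces an action on the algebraic monodromy group, and thereby a representation
$$\pi_1(X)\longrightarrow\Aut(\g)$$
extending the adjoint action of $\hG$. Each $W\in\cS_p$ has an open stabilizer and a determinant of finite order, so it descends to $X$ over some finite extension of $K$. Over such an extension, $\g$ is a local subsystem of $\bigoplus_W\End\,W$. In particular the representation is continuous. A point $x\in X(K)$ gives
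$$\rho_x:\mathrm{Gal}(\bK/K)\longrightarrow\Aut(\g).$$

Petrov \cite{Pe} has shown that a geometrically irreducible $\bQ_p$-local system over a $p$-adic field is de Rham after a twist by a Galois character. Hence $\g$ is de Rham at every place above $p$.

\begin{lem}\label{global}
The representations $\rho_x$ for $x\in X(e,S)$ are pure of weight zero at almost all primes. As linear representations they have only finitely many semi-simplifications.
\end{lem}

\emph{Proof.} The image of $\hG$ is virtually pro-$p$, so its order involves only finitely many primes. Invert these primes and enlarge $S$ to a finite set $S'$. By Grothendieck's specialization theorem, the conjugation action of $\pi_1(X)$ on that image then factors through the fundamental group of the model of $X$ over the $S'$-integers. So $\g$ is lisse on this model, with the same geometric monodromy on all fibres. On a finite cover of a special fibre, each $\g_j$ is irreducible with trivial determinant. It is therefore pure of weight zero \cite{La,De2}.

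Let $\cX$ be the stack obtained from the model of $\bX$ by removing the $D_i$ with $e_i=\infty$ and extracting an $e_i$-th root of the others. Points of $X(e,S)$ extend to integral points of $\cX$. Since $\gamma_i^{e_i}$ acts trivially on $\g$, purity of the branch locus extends $\g$ to $\cX$ over the $S'$-integers. Thus all the $\rho_x$ are unramified outside $S'$. The trace of Frobenius at a prime outside $S'$ takes finitely many values, because $\cX$ has finitely many points over the residue field. By Faltings's lemma (see \cite[\S2]{LV}), the traces at a fixed finite set of primes determine the semi-simplification. \hfill$\Box$

\medskip
We next transfer Proposition \ref{gap} to $p$-adic Hodge filtrations. We use the following results of Liu--Zhu, Diao--Lan--Liu--Zhu and Lan--Liu--Zhu \cite{LZ,DLLZ,LLZ}. On a smooth variety over a finite extension $F\subset\bQ_p$ of $\Q_p$, there is an exact tensor functor from de Rham local systems to filtered algebraic bundles with regular integrable connection, satisfying Griffiths transversality. It commutes with pull-back. For $\bQ_p$-coefficients we take the component belonging to the inclusion $F\subset\bQ_p$, and call the functor $\D$. There are compatible de Rham comparison isomorphisms for cohomology with and without compact supports. On a curve, if $\bL$ is unipotent at infinity, then $\D(\bL)$ has a filtered logarithmic extension with nilpotent residues, compatible with tensor operations.

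The next lemma is an instance of Faltings's $p$-adic Simpson correspondence \cite{Fa}.

\begin{lem}\label{line}
Let $C/F$ be a smooth curve with completion $\bar C$, and let $\bL$ be a de Rham local system on $C$, unipotent at infinity. Let $(\mathcal E,\theta)$ be the graded Higgs bundle of the logarithmic extension of $\D(\bL)$. Suppose that the geometric monodromy fixes no line in $\bL\otimes\C_p$. Then there is no non-zero map to $\ker\theta$ from a line bundle of degree $\geq0$ on $\bar C_{\C_p}$.
\end{lem}

\emph{Proof.} Let $\mathcal L$ be such a line bundle. Passing to a subsheaf, we may assume that it has degree zero. Let $\nu$ be the projection from the pro-Kummer-\'etale site of $\bar C_{\C_p}$ to the analytic site. By \cite{DLLZ}, $(\mathcal E,\theta)$ is the Higgs bundle $\nu_*(\bL\otimes\cO\C_{\log})$, and the kernel of the Higgs field on the period sheaf $\cO\C_{\log}$ is the completed structure sheaf $\hat\cO$. So we get a non-zero map
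$$\mathcal L\otimes\hat\cO\longrightarrow\bL\otimes\hat\cO .$$
A line bundle of degree zero over $\C_p$ satisfies $\mathcal L\otimes\hat\cO\simeq\psi\otimes\hat\cO$ for a continuous character $\psi:\pi_1(\bar C_{\C_p})\to\C_p^*$ \cite{DW,Fa,He}. On the universal pro-finite Kummer cover, the global sections of $\hat\cO$ are the constants, by the primitive comparison theorem in degree zero \cite{DLLZ2}. Evaluating the map there embeds $\psi$ in $\bL\otimes\C_p$, contrary to the hypothesis. \hfill$\Box$

\begin{prop}\label{hodge}
Let $v$ be a place of $K$ above $p$.
\begin{itemize}
\item[(a)] The identity component of the differential Galois group of $\D(\g)$ at $v$ is $G$.
\item[(b)] At least $\epsilon|I|$ of the factors $\D(\g_j)$, $j\in I$, have a non-trivial Hodge filtration.
\item[(c)] All Hodge weights of $\D(\g)$ have absolute value less than $n^2$.
\end{itemize}
\end{prop}

\emph{Proof.} Choose an embedding $\bK\to\bQ_p$ inducing $v$, and let $\tau$ be its composite with $\iota^{-1}$. Work over a finite extension $F$ of $K_v$ to which every $W\in\cS_p$ descends as a de Rham local system. Choose a curve $C\to X_F$ whose geometric fundamental group has open image in $\hG$, and on which $\bigoplus W$ is unipotent at infinity with connected geometric monodromy group $\mathbf G$.

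Let $\mathbf P$ be the arithmetic monodromy group of $\bigoplus W$ on $C$. Identifying fibre functors over $\bQ_p$, we view the differential Galois group $\mathbf G'$ of $\bigoplus\D(W)|_C$ as a subgroup of $\mathbf P$. It lies in $\mathbf G$, since representations of $\mathbf P/\mathbf G$ come from $F$ and give trivial connections. By Chevalley's theorem, $\mathbf G'$ is the stabilizer of a line in some representation $R$ of $\mathbf P$. This line defines a subconnection of rank one of $\D(R)$. As $\mathbf G$ is connected, semi-simple and normal, we have $R=R^{\mathbf G}\oplus R'$, where $R'$ has no $\mathbf G$-stable line.

Suppose the subconnection had a non-zero image in $\D(R')$, and let $\mathcal L$ be its saturation in the logarithmic extension. The residues on $\mathcal L$ are nilpotent, hence zero, so $\deg\mathcal L=0$. Take $a$ maximal with $\mathcal L\subset F^a$. Then $\mathcal L\to\gr^a$ is non-zero. It lands in $\ker\theta$, because $\mathcal L$ is stable under the connection. This contradicts Lemma \ref{line}. So the line lies in $R^{\mathbf G}$, and $\mathbf G'=\mathbf G$.

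This proves (a). It also proves (c): the connection $\D(\g_j)|_C$ is irreducible, so by transversality its weights have no gaps, and they are symmetric about zero.

We claim that $W\mapsto\D(W)$, followed by $\iota^{-1}$ and the complex Riemann--Hilbert correspondence, is a bijection
$$\cS_p\longrightarrow\cS^\tau.$$
We have just seen that $\D(W)$ is strongly irreducible, and its determinant has order dividing $M$. Let $C_0\subset X$ be a general curve section, so that its closure meets every $D_i$ transversally. On a cover of $C_0$ ramified to order $M$ at infinity, $W$ is unipotent, and hence so is $\D(W)$. On a cover ramified to order $e_i<\infty$ over $D_i$, the local system $\End\,W$ extends across those points, and hence so does $\End\,\D(W)$. This verifies the local conditions. A class in $H^1(X,\End^0W)$ is trivial on all the $\gamma_i$ exactly when its restriction to $C_0$ comes from $H^1_c(C_0,\End^0W)$. The comparison isomorphisms therefore show that $\D(W)$ is cohomologically rigid if $W$ is. In the geometric case, $\D(W)$ is generically a summand of the Gauss--Manin connection of our family. So the map is well defined. It is injective by the comparison for $H^0(\mathrm{Hom}(W,W'))$, and the two sets have the same finite cardinality. The claim follows.

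Since $\mathbf G'=\mathbf G$, we get a bijection $J_p\to J^\tau$ on simple factors. Composed with the identification $J^\tau\simeq J_p$, it becomes a permutation $\delta$ of $J_p$. Using covers of $C_0$ ramified to order $m(j)$, we see that $m(\delta j)$ divides $m(j)$. As $J_p$ is finite, $m(\delta j)=m(j)$. Thus $\D$ carries $I$ onto $I^\tau$.

By Proposition \ref{gap}, it remains to show that $\D(\g_j)$ is unitary if its filtration is trivial. In that case the Higgs field vanishes on all its exterior powers. Each exterior power of $\g_j|_C$ is the sum of a geometrically constant local system and one to which Lemma \ref{line} applies. Hence the logarithmic extension of $\D(\g_j)|_C$ has no subbundle of positive degree. On the other hand, this connection underlies an irreducible polarized complex variation of Hodge structure, whose graded Higgs bundle is stable of degree zero \cite{Si1}. If that variation had more than one Hodge type, the smallest step of its Hodge filtration would be a proper Higgs quotient of the graded bundle, and so would have positive degree. So there is one Hodge type, and the monodromy is unitary. \hfill$\Box$

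\medskip
Suppose now that $K_v=\Q_p$, and fix an element $w$ of the Weil group of $\Q_p$ lifting Frobenius. Through Fontaine's Weil--Deligne representation, $w$ acts $\bQ_p$-linearly on $\D(R)$ for every de Rham representation $R$, compatibly with tensor products.

Let $Y/\Q_p$ be an \'etale chart of $\cX$, and let $y_0\in Y(\Q_p)$. By Shimizu's monodromy theorem \cite{Sh} (see also \cite{BS}), for $y$ near $y_0$ parallel transport is an isomorphism of Lie algebras
$$\D(\g)_y\simeq\D(\g)_{y_0}$$
that commutes with $w$. Transporting the Hodge filtration defines the period map $\Phi$ near $y_0$. It takes values in a flag variety $\cF=\prod_{j\in I}\cF_j$ of $G$.

\begin{lem}\label{AS}
Let $\Theta\subset\cF$ be closed of codimension greater than $\dim X$. Then the points $y$ sufficiently near $y_0$ with $\Phi(y)\in\Theta$ are not Zariski dense.
\end{lem}

\emph{Proof.} Extend scalars to $\C$ by $\iota^{-1}$, and pass to a finite \'etale cover on which the differential Galois group is $G$. Let $P\to Y$ be the principal $G$-bundle of the connection. The Hodge filtration gives an equivariant algebraic map $P\to\cF$, and the inverse image $Q$ of $\Theta$ has dimension less than $\dim G$. The Ax--Schanuel theorem of \cite[Theorem A]{BCFN} applies to connections with semi-simple Galois group. It says that if $Z$ is a component of the intersection of a subvariety $Q$ with a horizontal leaf, and $\dim Q<\dim Z+\dim G$, then $Z$ projects into a proper subvariety of $Y$. So a non-zero regular function $f$ vanishes on the complex analytic germ of $\Phi^{-1}(\Theta)$ at $y_0$.

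A power of $f$ then lies in the ideal of formal power series generated by the pull-backs of local equations of $\Theta$. The same series describe the $p$-adic period map. Since completion is faithfully flat, $f$ vanishes on the $p$-adic germ as well. \hfill$\Box$

\section{Proof of the theorems}

Theorem \ref{A} follows from Theorem \ref{B} and Lemma \ref{spec}. Indeed, we may replace $K$ by the given extension, and after enlarging $S$ the integral points of any model lie in $X(e,S)$ for every $e$. For Corollary \ref{C}, the two theorems give $m(V)\leq N$ for every $V$ in question of rank $n$. This leaves finitely many conjugacy classes in $\mathrm{PGL}_n$ for the $\gamma_i$, and the projective representation of $V$ is isolated among those with its local classes.

We turn to Theorem \ref{B}. Let $\tilde K$ be the Galois closure of $K$ over $\Q$, and let $\ell$ be the exponent of $\mathrm{Gal}(\tilde K(\mu_m)/\tilde K)$. Put
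$$L=\ell/(sn^2)!\,.$$
The exponent of $(\Z/m)^*$ tends to infinity with $m$. So by (\ref{mlarge}) we can choose $N$, independent of $V$ and $S$, such that $m(V)>N$ implies
\begin{equation}\label{choice}
\frac{\epsilon L}{n^4+1}-n^2>\dim X .
\end{equation}
By the Chebotarev theorem, there is a prime $p$ that splits completely in $K$ and has order $\ell$ modulo $m$. We take it prime to $S$, to $m$ and to the finite $e_i$.

For $x\in X(e,S)$, the Zariski closure of the image of $\rho_x$ has a Levi decomposition. There is a cocharacter $\lambda$ of $G$ that commutes with the Levi factor $H$ and contracts the unipotent radical \cite[\S2]{Ri2}. Let $U=\prod_jU_j$ be the unipotent radical of the parabolic subgroup of $G$ defined by $\lambda$, with Lie algebra $\fu=\bigoplus_j\fu_j$. Then $\rho_x$ takes values in $U\rtimes H$, and its projection $\rho$ to $H$ is a semi-simplification of $\rho_x$.

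By Lemma \ref{global}, there are finitely many $\rho$ up to $\mathrm{GL}(\g)$-conjugacy. By Richardson's theorem on reductive pairs \cite{Ri1}, there are finitely many up to $G$-conjugacy. For a given $\rho$ we may conjugate $\lambda$ into a fixed maximal torus of the centralizer of $H$, which leaves finitely many choices for $U$. So it suffices to prove non-density for a subset $\Sigma\subset X(e,S)$ on which, after conjugation, $H$, $U$ and $\rho$ are constant.

For each $v|p$, choose an isomorphism between the fibre functor $R\mapsto\D(R\circ\rho|_{K_v})$ on representations of $H$ and the forgetful functor. Then $w$ acts through an element $h_v\in H$. The Hodge filtration is split by a cocharacter $\mu_v$ of $H$, with $F^a$ the sum of the spaces of weight $\geq a$. Let $F_v=(F_{v,j})$ be the resulting filtration on $\g$. It is a point of a flag variety $\cF_v=\prod_j\cF_{v,j}$. Let $Z_v\subset\Aut(\g)$ be the centralizer of the semi-simple part of $h_v$. We need two estimates.

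\begin{claim}\label{c1}
For every $v|p$ we have $\dim Z_v\leq n^2|I|/L$. Moreover $|I|\geq L$.
\end{claim}

\begin{claim}\label{c2}
For some $v|p$, the orbit $U\cdot F_v$ has codimension at least $\epsilon|I|/(n^4+1)$ in $\cF_v$.
\end{claim}

Grant these, and take $v$ as in Claim \ref{c2}. By (\ref{choice}),
\begin{equation}\label{codim}
\dim\cF_v-\dim(Z_v\cdot U\cdot F_v)\ \geq\ \frac{|I|}{L}\Big(\frac{\epsilon L}{n^4+1}-n^2\Big)\ >\ \dim X .
\end{equation}

Let $x\in\Sigma$. The fibre functor $R\mapsto\D(R\circ\rho_x|_{K_v})$ on representations of $U\rtimes H$ can be identified with the forgetful functor so as to extend the choice made for $H$. Then $w$ acts through an element of $Uh_v$. The semi-simple part of this element is $U$-conjugate to that of $h_v$, and we adjust the identification to make the two equal. The Hodge filtration is split by a cocharacter of $U\rtimes H$. This is $U$-conjugate to its projection to $H$, so the filtration on $\g$ belongs to $U\cdot F_v$.

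Now suppose that $x$ lifts to a point $y$ of a chart $Y$, near $y_0\in Y(\Q_p)$. Composing with parallel transport gives an isomorphism of Lie algebras
$$\alpha_y:\g\longrightarrow\D(\g)_{y_0}.$$
It carries the semi-simple part of $h_v$ to that of $w$, and $\Phi(y)\in\alpha_y(U\cdot F_v)$. Any two isomorphisms with the first property differ by an element of $Z_v$. So for one fixed $\alpha$, all these $\Phi(y)$ lie in $\alpha(Z_v\cdot U\cdot F_v)$. By (\ref{codim}) and Lemma \ref{AS}, the points of $\Sigma$ that lift to a small neighbourhood of $y_0$ are not Zariski dense.

There are finitely many \'etale charts of $\cX$ over $\Z_p$ such that every point of $\Sigma$ lifts to a $\Z_p$-point of one of them. Locally they are given by $z_i^{e_i}=u_if_i$, where $f_i$ is an equation of $D_i$ and $u_i$ runs over the units modulo $e_i$-th powers. Their sets of $\Z_p$-points are compact, so finitely many of the neighbourhoods suffice. Hence $\Sigma$ is not Zariski dense.

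\medskip
\emph{Proof of Claim \ref{c1}.} The permutation representation of $H$ on $I$ has finite image. So $h_v$ permutes $I$ with the same cycle lengths as an element $g\in\pi_1(X)$ lying over $w$. If $g^a$ fixes $j$, then raising to the power $p^a$ permutes $\Lambda(j)$. By (\ref{eig}), raising to the power $p^{a(sn^2)!}$ fixes $\Lambda(j)$ pointwise, and hence fixes $\mu_m$. Thus $\ell$ divides $a(sn^2)!$, and every cycle has length at least $L$. In particular $|I|\geq L$. The semi-simple part of $h_v$ induces the same permutation. A vector fixed by it is determined by one component in each cycle, and each component has dimension less than $n^2$. \hfill$\Box$

\medskip
\emph{Proof of Claim \ref{c2}.} Let $d(v,j)$ be the sum of the weights of $\mu_v$ on $\fu_j$. The group $H$ preserves $\fu$, so $\det\fu$ is a Galois character. It is de Rham above $p$, and so comes from an algebraic Hecke character. That character has weight zero by Lemma \ref{global}. The exponents of its infinity type at complex conjugate embeddings therefore add up to zero. As $p$ splits completely, these exponents are, up to a common sign, the numbers $\sum_jd(v,j)$. Thus
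\begin{equation}\label{balance}
\sum_{v|p}\sum_{j\in I}d(v,j)=0 .
\end{equation}

Call a pair $(v,j)$ \emph{active} if $\mu_v$ acts non-trivially on $\g_j$. By Proposition \ref{hodge}(b), there are at least $\epsilon|I|[K:\Q]$ active pairs, and the others have $d(v,j)=0$. Let $a$ be the number of active pairs for which $U_j\cdot F_{v,j}$ is dense in $\cF_{v,j}$, and let $b$ be the number of remaining active pairs.

If the orbit is dense, then $\fu_j+F^0\g_j=\g_j$. Since $\mu_v$ preserves $\fu_j$, the space $\fu_j$ then contains all the spaces of negative weight. It is isotropic for the Killing form, so it contains no non-zero vector of positive weight. Hence $d(v,j)\leq-1$ for each of the $a$ pairs. For the other $b$ pairs, $d(v,j)\leq n^4$ by Proposition \ref{hodge}(c). So (\ref{balance}) gives $a\leq n^4b$, and
$$b\geq\frac{\epsilon|I|[K:\Q]}{n^4+1}.$$
One of the $[K:\Q]$ places above $p$ accounts for at least $b/[K:\Q]$ of these pairs. Each of them contributes at least one to the codimension of $U\cdot F_v=\prod_jU_j\cdot F_{v,j}$. \hfill$\Box$

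\medskip
We end with an illustration of Theorem \ref{B}. Fix a non-singular form $h$ over $K$ of degree $d\geq3$ in $r$ variables. Let $\mathbb A$ be the affine space of polynomials $f$ with leading form $h$. Those for which $f=0$ is singular make up an irreducible hypersurface $\Delta=0$, and we let $X$ be its complement.

For $k$ divisible by $4$ and prime to no particular constraint other than $k>\max(d,5)$, let $V$ be the part of $H^r(\{y^k=f\})$ on which $\mu_k$ acts by a faithful character. It has rank $(d-1)^r$ and is of geometric origin. By twisted Picard--Lefschetz theory \cite{Gi}, it is non-degenerately paired with its conjugate and is spanned by conjugate vanishing cycles. The loops around $\Delta=0$ act by complex reflections of order $k$ in these cycles. So $V$ is irreducible.

It is even strongly irreducible. A reflection of order greater than two preserves every block of a system of imprimitivity, and a reflection is not a tensor product of two maps of rank at least two. By Clifford theory, the only remaining alternative is a finite primitive reflection group, and these have no reflections of order greater than five.

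Apply Theorem \ref{B}, over an extension of $K$ if necessary, to a compactification containing the complement in $\mathbb A$ of the singular locus of $\Delta=0$. We find the following for all large $k$ divisible by $4$, and all $S$. Among the $S$-integral polynomials $f$ whose reductions avoid that singular locus, those for which $\Delta(f)$ is an $S$-unit times a $k$-th power are not Zariski dense in $\mathbb A$.

\end{document}
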